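\documentclass[a4paper,10pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Leb}{\mathrm{Leb}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\title{\Large\textsc{Non-smooth bifurcations and strange non-chaotic attractors: Typical forcing and arbitrary frequencies}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Lyapunov exponents of nonlinear circle and interval maps with an additive forcing term. For a prevalent set of smooth forcing functions, we obtain counterparts of the positivity theorem of Herman and the continuity theorem of Bourgain and Jitomirskaya on analytic linear cocycles. No parameter is excluded and no Diophantine condition is imposed.

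The exponents at a quasiperiodically forced saddle-node bifurcation depend continuously on the frequency and on all other parameters. For a non-Diophantine frequency the bifurcation is non-smooth at any given amplitude, and for steep fibre maps it is non-smooth at all frequencies simultaneously. The Arnold circle map with large forcing has a strange non-chaotic attractor at every parameter where it is not mode-locked. All this follows from a bound on the speed of convergence of finite-time exponents, which is uniform over all invariant measures and also holds for random forcing.
\end{abstract}

\section{Introduction}

When a saddle-node bifurcation is driven by an external process, the attractor and the repeller need not merge. Anagnostopoulou and J\"ager \cite{AJ} showed, for very general forcing, that there is a well-defined critical parameter, at which the two invariant graphs either become neutral or keep non-zero Lyapunov exponents. Under quasiperiodic forcing the second case produces a strange non-chaotic attractor (SNA), and the bifurcation is called \emph{non-smooth}. Their theorem does not say which case occurs, nor how this depends on the system. The same questions arise for forced circle maps, where SNAs are seen numerically between the mode-locked parameters \cite{DGO}.

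Our aim is to treat these questions for skew products
\begin{equation}\label{e.intro}
(\theta,x)\ \mapsto\ \big(\theta+\alpha,\ h_{p,\theta}(x)+b\,g(\theta)\big),\qquad \theta\in\T^d ,
\end{equation}
where the fibre maps $h_{p,\theta}$ are nonlinear diffeomorphisms depending on finitely many parameters $p$. We take the forcing function $g$ from a prevalent subset of $C^\infty(\T^d)$, which is the infinite-dimensional version of a set of full measure. For such $g$ we prove the following.
\begin{itemize}
\item The exponents at a saddle-node bifurcation are continuous in $(\alpha,p,b)$, at all frequencies $\alpha$ (Theorem~\ref{t.continuity}).
\item For a given non-Diophantine $\alpha$, the bifurcation is non-smooth, however small $g$ is (Theorem~\ref{t.liouville}).
\item For steep fibre maps, all invariant measures have large exponents, at all parameters and all frequencies (Theorem~\ref{t.steep}).
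\item For any circle diffeomorphism $h$ other than a rotation and large $b$, every ergodic measure has exponent close to $\int\log h'<0$ or to $\int h'\log h'>0$. This holds for all rotation parameters, and for all rationally independent $\alpha$ away from finitely many rational points (Theorem~\ref{t.large}).
\end{itemize}
In the last two situations, every parameter of a family of circle maps is either mode-locked or carries an SNA (Corollary~\ref{c.sna}).

Results of this kind are classical for analytic $\mathrm{SL}(2,\R)$-cocycles. Positivity is due to Herman \cite{H} and Sorets and Spencer \cite{SS}, and continuity to Bourgain and Jitomirskaya \cite{BJ} and Bourgain \cite{Bo}. The proofs rest on subharmonicity, which is not available for nonlinear fibre maps. The nonlinear theory has instead been built on multiscale induction, following Young \cite{Y} and Bjerkl\"ov \cite{Bj}. It gives SNAs for sets of frequencies of positive measure \cite{J2}, recently also for maps with two attracting fixed points \cite{Ra}, and for sets of rotation parameters of positive measure at Diophantine frequencies \cite{J3}. Non-smooth saddle-node bifurcations were obtained by J\"ager \cite{J1} for forcing with a sharp peak. Fuhrmann \cite{F} obtained them for a $C^2$-open class of families with a non-degenerate extremum. Both assume a Diophantine frequency. These works apply to explicit forcing functions, whereas our results say nothing about any particular function, such as the cosine. In exchange, we reach every parameter. This matters in bifurcation theory, where the parameters of interest form a null set.

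The proofs use one mechanism. Contraction along an orbit can only be lost if it is followed by expansion, that is, if the orbit contains a finite piece of a sink-source orbit in the sense of \cite{J1}. By monotonicity, such a piece survives only in an exponentially short range of shifts of the forcing. For typical $g$ these pieces are therefore rare, at all parameters and along all orbits at once. Choosing the sampling function at random is an idea from the theory of Schr\"odinger operators, see Chan \cite{Ch}, Chulaevsky \cite{Chu} and Chulaevsky and Sodin \cite{CS}. Proposition~\ref{p.rare} may be read as a nonlinear Wegner estimate, and the count of sink-source pieces replaces the Thouless formula. The comparison of times $n$ and $2n$ is familiar from Goldstein and Schlag \cite{GS}.

Section~\ref{s.prelim} fixes the notation, and Section~\ref{s.main} contains the convergence estimate on which everything else depends. We apply it to saddle-node bifurcations in Section~\ref{s.sn} and to the non-vanishing of exponents in Section~\ref{s.nonzero}. Section~\ref{s.examples} treats the arctan family of \cite{AJ} and the Arnold circle map.

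\section{Invariant measures, Lyapunov exponents and prevalence}\label{s.prelim}

We let $\T=\R/\Z$ and write $\|\cdot\|$ for the distance to $\Z$. A vector $\alpha\in\T^d$ is \emph{rationally independent} if $\|k\cdot\alpha\|>0$ for all $k\in\Z^d\setminus\{0\}$. It is \emph{Diophantine} if $\|k\cdot\alpha\|\ge c|k|^{-\sigma}$ for some $c,\sigma>0$ and all these $k$. All measures are Borel probability measures.

For a skew product $f(\theta,x)=(\omega(\theta),f_\theta(x))$ with increasing fibre maps, let $S_n(\theta,x)=\log(f^n_\theta)'(x)$. If $\nu$ is $f$-invariant, then $\lambda(\theta,x)=\lim S_n(\theta,x)/n$ exists $\nu$-a.e.\ and in $L^1(\nu)$. We put
\[
\lambda(\nu)=\int S_1\,d\nu,\qquad \Lambda(\nu)=\int|\lambda(\theta,x)|\,d\nu,\qquad \Lambda_n(\nu)=\frac1n\int|S_n|\,d\nu .
\]
By subadditivity, $\Lambda=\lim\Lambda_n=\inf\Lambda_n$. We have $\Lambda(\nu)=|\lambda(\nu)|$ exactly when $\lambda(\theta,x)$ does not take both signs with positive probability. In particular this holds for ergodic $\nu$.

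A subset of $C^\infty(\T^d)$ is \emph{prevalent} if its complement lies in a Borel set $B$ for which there is a random function $\gamma\in C^\infty(\T^d)$ with $\Prob(g_0+\gamma\in B)=0$ for every $g_0\in C^\infty(\T^d)$. Prevalent sets are dense, and prevalence is preserved under scaling and countable intersections \cite{HSY}.

Except in Theorem~\ref{t.liouville}, we use the Gaussian series $\gamma=\sum_k w_k^{-1}\xi_ke_k$. Here $(e_k)_{k\in\Z^d}$ is the real Fourier basis, the $\xi_k$ are independent standard normal variables, and $w_k=\exp(\log^2(2+|k|))$. For $\chi=\sum\chi_ke_k$ let $\|\chi\|_*^2=\sum w_k^2\chi_k^2$.

\begin{lemma}\label{l.gauss}
(a) If $0<\|\chi\|_*<\infty$, then $\gamma=\gamma^\perp+\xi\chi$, where $\xi$ is a centred normal variable of variance $\|\chi\|_*^{-2}$ which is independent of $\gamma^\perp$.

(b) There is $C_1$ with the following property. For every finite non-empty $Z\subset\T^d$ and $0<r\le1/2$, some $\chi$ with $\|\chi\|_*\le\exp(C_1\log^2r)$ equals $1$ on $Z$ and vanishes at distance $\ge r$ from $Z$.
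\end{lemma}

\begin{proof}
For (a), take $\xi=\|\chi\|_*^{-2}\sum w_k\chi_k\xi_k$. For (b), fix a Gevrey function $\phi\ge0$ of integral one, supported in the unit ball, with $|\hat\phi(y)|\le Ce^{-|y|^{1/2}}$. Rescale it to radius $r/4$ and convolve it with the indicator function of $B_{r/2}(Z)$. This gives $\chi$ with $|\chi_k|\le C\exp(-(r|k|)^{1/2}/2)$. The terms with $|k|\le r^{-2}$ contribute at most $\exp(C\log^2r)$ to $\|\chi\|_*^2$. The others have a bounded sum, since $r|k|\ge|k|^{1/2}$ for them.
\end{proof}

\section{Uniform convergence of Lyapunov exponents}\label{s.main}

In this section the base need not be a translation. Fix a measure $\mu$ on $\T^d$, a parameter set $P\subseteq\R^D$ and a locally bounded function $A:P\to[e,\infty)$ with $|p|\le A(p)$. For $p\in P$ let $\omega_p$ be a $\mu$-preserving homeomorphism of $\T^d$. Let $h_{p,\theta}:\R\to\R$ be lifts of orientation-preserving circle diffeomorphisms. We assume that $\omega_p(\theta)$ and $h'_{p,\theta}(x)$ are continuous in all variables, and that for some $C_0,s>0$ the following hold.
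\begin{itemize}
\item[(a1)] $\mu(B_r(\theta))\le C_0r^s$ for all $\theta$ and $r$;
\item[(a2)] $d(\omega_p^n\theta,\omega_{p'}^n\theta)\le C_0|n|^{C_0}|p-p'|$ for all $n\in\Z$;
\item[(a3)] $A(p)^{-1}\le h'_{p,\theta}\le A(p)$, and $\log h'_{p,\theta}$ is $A(p)$-Lipschitz in $x$;
\item[(a4)] $|h_{p,\theta}(x)-h_{p',\theta'}(x)|\le\max\{A(p),A(p')\}\,\big(|p-p'|+d(\theta,\theta')\big)$.
\end{itemize}
Given $g$, we consider the maps
\[
f_{p,b}(\theta,x)=\big(\omega_p(\theta),\ h_{p,\theta}(x)+b\,g(\theta)\big)
\]
of $\T^d\times\T$. We denote by $\mathcal M(p,b)$ the set of their invariant measures that project to $\mu$.

\begin{theorem}[Uniform convergence]\label{t.main}
For prevalent $g\in C^\infty(\T^d)$ there is a constant $C$ such that
\begin{equation}\label{e.main}
0\ \le\ \Lambda_n(\nu)-\Lambda(\nu)\ \le\ C\,\frac{\log A(p)+\log^2n}{n}
\end{equation}
for all $p\in P$, $b\ge1$, $\nu\in\mathcal M(p,b)$ and $n\ge1$. In particular, $\Lambda$ is a continuous function of $(p,b,\nu)$, with the weak topology on measures.
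\end{theorem}

\begin{remarks}\label{r.main}
(a) Translations $\omega_p(\theta)=\theta+\alpha$ with $\mu=\Leb$ satisfy (a1) and (a2), when $\alpha\in[0,1]^d$ is part of $p$. If $\omega$ does not depend on $p$, then (a2) is void. So any homeomorphism preserving a measure with (a1) is allowed, including those of positive entropy.

(b) The constant does not depend on $b$. Applying the theorem to $g/j$ for all $j\in\mathbb N$ gives continuity for all $b>0$.

(c) The theorem covers families of increasing $C^2$ maps with positive derivative on a compact interval $X$. Rescale $x$ so that $X$ and its images have length at most $1/4$. Then extend the derivative piecewise linearly over the complementary arc, with total integral one. This can be done with bounds in (a3) and (a4) that are polynomial in the original ones. It does not affect invariant measures on $\T^d\times X$ or their exponents.

(d) Some exceptional set is unavoidable. Lyapunov exponents can be discontinuous even for smooth linear cocycles over a Diophantine rotation \cite{WY}.
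\end{remarks}

We need three auxiliary statements. Fix $c_0>0$ with $C_1c_0^2\le1/10$ and put $c_1=sc_0/4$. Throughout, $R$ is an integer that is large in terms of the fixed constants, and
\[
N=\lceil e^{c_1\sqrt R}\rceil,\qquad Q=\lceil3Ne^{R/10}\rceil,\qquad Y=\tfrac1Q\Z/\Z\subset\T .
\]
When $p,b,g$ and $\theta$ are given, we write $f_l$ for the fibre map of $f_{p,b}$ over $\omega_p^l(\theta)$.

\begin{definition}
A point $\theta$ is \emph{$t$-resonant} if there are integers $i<0<k$ with $k-i\le N$ and points $x_i,\dots,x_k\in\T$ such that $x_i,x_k\in Y$ and
\[
\|x_{l+1}-f_l(x_l)\|\le t\qquad(i\le l<k).
\]
\end{definition}

This is a closed condition on $(\theta,g)$. It involves only the values of $g$ on the \emph{window} $W(\theta)=\{\omega_p^l(\theta):|l|\le N\}$.

Along an orbit $(x_l)$, write $S_l$ for $S_l(\theta,x_0)$. A \emph{valley} is a triple $i<j<k$ with $S_i\ge S_j+R$ and $S_k\ge S_j+R$. Its \emph{length} is $k-i$ and its \emph{bottom} is $j$.

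\begin{lemma}\label{l.valley}
Suppose $A=A(p)\le e^{R/20}$. If an orbit over $\theta$ has a valley of length at most $N$ with bottom $j$, then $\omega_p^j(\theta)$ is $e^{-R}$-resonant.
\end{lemma}

\begin{proof}
We may assume $j=0$. Choose $i$ and $k$ as close to $0$ as possible. Then $S_l\le S_i$ for $i\le l\le0$ and $S_l\le S_k$ for $0\le l\le k$. Let $\delta=1/Q$, so that $\delta\le1/(3A^2N)$. Pick $y_i\in Y$ within $\delta$ of $x_i$, and let $y_l$ be its forward orbit. By (a3),
\[
\|y_{l+1}-x_{l+1}\|\le e^{S_{l+1}-S_l}\,e^{A\|y_l-x_l\|}\,\|y_l-x_l\| .
\]
Since $e\delta AN\le1$, induction gives $\|y_l-x_l\|\le e\delta\,e^{S_l-S_i}$ for $i\le l\le0$. Hence $\|y_0-x_0\|\le e\delta e^{-R}$.

The logarithms of the derivatives of the inverse maps are $A^2$-Lipschitz. So the same argument applies to the backward orbit $z_l$ of a point $z_k\in Y$ within $\delta$ of $x_k$, and gives $\|z_0-x_0\|\le e\delta e^{-R}$. As $2e\delta\le1$, the sequence $y_i,\dots,y_{-1},z_0,\dots,z_k$ has the required properties.
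\end{proof}

\begin{lemma}\label{l.shift}
Fix $p,b,g$ and $\theta$. Let $\Sigma$ be the set of $u\in\R$ for which $\theta$ is $2e^{-R}$-resonant once all $f_l$ are replaced by $f_l+u$. Then $\Sigma$ is $1$-periodic and $\Leb(\Sigma\cap[0,1])\le e^{-R/2}$.
\end{lemma}

\begin{proof}
Periodicity is clear. Let $t=2e^{-R}$ and $u\in\Sigma\cap[0,1]$. Lift the corresponding sequence to $\R$, with $x_i\in[0,1)$ and errors at most $t$. There are at most $N^2Q$ choices of $(i,k,x_i)$. By monotonicity, $x_k$ lies between the endpoints of the true orbits of $x_i$ for the shifts $-1$ and $2$. These differ by $3(k-i)\le3N$, which leaves at most $4NQ$ values for $x_k\in\frac1Q\Z$.

Suppose two shifts $u$ and $u'>u+2t$ have sequences $(x_l)$ and $(x_l')$ with the same $(i,k,x_i)$. Then $x'_l>x_l$ for all $l>i$, by induction, so their endpoints differ. Each choice of $(i,k,x_i,x_k)$ therefore accounts for a set of diameter at most $2t$. The total measure is at most $16N^3Q^2e^{-R}$, which is less than $e^{-R/2}$ for large $R$.
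\end{proof}

\begin{proposition}[Resonances are rare]\label{p.rare}
For prevalent $g$ there is $R_0$ such that, for all $R\ge R_0$, all $p$ with $A(p)\le e^{R/20}$ and all $b\ge1$,
\[
\mu\{\theta:\theta\text{ is }e^{-R}\text{-resonant}\}\ <\ 1/N .
\]
\end{proposition}

\begin{proof}
Let $g=g_0+\gamma$. For integers $\ell\ge R$ put
\[
P_{R,\ell}=\big\{(p,b):\ A(p)\le e^{R/20},\ b\ge1,\ \max\{R,\lceil\log b\rceil\}=\ell\big\}.
\]
Let $r=e^{-c_0\sqrt\ell}$ and $m=\ell^2$. In the first two steps we fix $(p,b)\in P_{R,\ell}$, and $E\subseteq\T^d$ denotes the random set of $2e^{-R}$-resonant points. We say two points are \emph{apart} if their windows have distance at least $r$.

\medskip\noindent\emph{Step 1: If $\theta_1,\dots,\theta_m$ are pairwise apart, then $\Prob(\theta_1,\dots,\theta_m\in E)\le(4N)^{-m}$.}

Fix $i$, and let $\chi$ be given by Lemma~\ref{l.gauss}(b) for $Z=W(\theta_i)$. Then $\|\chi\|_*\le e^{\ell/10}$. This implies $\|\chi\|_*/b\le e^{R/10}$, because either $\ell=R$ or $b>e^{\ell-1}$. Write $\gamma=\gamma^\perp+\xi\chi$. The events $\{\theta_j\in E\}$ with $j\ne i$ depend only on $\gamma^\perp$, since $\chi$ vanishes on their windows. Given $\gamma^\perp$, the event $\{\theta_i\in E\}$ is $\{b\xi\in\Sigma\}$, with $\Sigma$ as in Lemma~\ref{l.shift} for the forcing $g_0+\gamma^\perp$.

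The density of $b\xi$ is unimodal and bounded by $\|\chi\|_*/b$. The density of $b\xi$ modulo $1$ is therefore at most $1+e^{R/10}$. So the conditional probability of $\{\theta_i\in E\}$ is at most $2e^{R/10}e^{-R/2}\le1/(4N)$. Applying this for $i=m,\dots,1$ in turn proves the claim.

\medskip\noindent\emph{Step 2: $\Prob(\mu(E)\ge1/N)\le2^{-m}$.}

By (a1) and the invariance of $\mu$, the points that are not apart from a given point have measure at most $\eta=C_0(2N+1)^2r^s$. Since $N^3\le8e^{3sc_0\sqrt\ell/4}$, we have $m\eta\le1/(2N)$ for large $R$ and all $\ell\ge R$. Suppose $\mu(E)\ge1/N$. Choosing points one after the other, we see that the pairwise apart $m$-tuples in $E^m$ have $\mu^m$-measure at least $(2N)^{-m}$. By Step~1 and Fubini's theorem, the expectation of this measure is at most $(4N)^{-m}$. Markov's inequality gives the claim.

\medskip\noindent\emph{Step 3: Passage to all parameters.}

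Choose a maximal $e^{-4\ell}$-separated subset of $P_{R,\ell}$. It has at most $e^{C\ell}$ elements. Let $B_{R,\ell}$ be the closed set of those $g$ for which $\mu(E)\ge1/N$ at one of these elements. By Step~2,
\[
\Prob(g_0+\gamma\in B_{R,\ell})\le e^{C\ell}2^{-\ell^2}
\]
for every $g_0$. This is summable over the pairs $R\le\ell$. By the Borel--Cantelli lemma, a prevalent $g$ lies in only finitely many $B_{R,\ell}$. Choose $R_0$ larger than all the corresponding $R$, and such that $\|g\|_{C^1}\le e^{R_0}$.

Now let $R\ge R_0$, $A(p)\le e^{R/20}$ and $b\ge1$. Then $(p,b)$ lies in some $P_{R,\ell}$, within $e^{-4\ell}$ of a chosen element $(p',b')$. By (a2) and (a4), the maps $f_l$ with $|l|\le N$ at these two parameters differ by at most $CN^{C_0}e^{2\ell}e^{-4\ell}\le e^{-R}$. So a point that is $e^{-R}$-resonant for $(p,b)$ is $2e^{-R}$-resonant for $(p',b')$. Such points have measure less than $1/N$.
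\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Let $g$ be as in Proposition~\ref{p.rare}. Fix $p,b,\nu$ and $n$, and write $f=f_{p,b}$ and $A=A(p)$. Put
\[
R=\big\lceil R_0+20\log A+(2\log n/c_1)^2\big\rceil ,
\]
so that $N\ge n^2$. Consider any orbit over $\theta$, and any family of valleys whose intervals $[i,k]$ lie in $[0,L]$ and have disjoint interiors. At most $L/N$ of them are longer than $N$. By Lemma~\ref{l.valley}, the family therefore has at most
\begin{equation}\label{e.count}
L/N+\#\{0<j<L:\ \omega_p^j(\theta)\text{ is }e^{-R}\text{-resonant}\}
\end{equation}
members. The $\nu$-integral of (\ref{e.count}) is at most $2L/N$. Now let
\[
V^-=\{S_n\le-R,\ S_n\circ f^n\ge R\},\qquad V^+=\{S_n\ge R,\ S_n\circ f^n\le-R\}.
\]
Take $L=2nJ$ and follow the orbit at the times $2nj$ with $0\le j<J$. Each visit to $V^-$ gives a valley $(2nj,\,2nj+n,\,2nj+2n)$. Two consecutive visits to $V^+$, at indices $j<j'$, give a valley from $2nj+n$ to $2nj'+n$. Its bottom is whichever of the times $2n(j+1)$ and $2nj'$ has the smaller value of $S$. In both cases the intervals have disjoint interiors. Integration gives $J\nu(V^\pm)\le1+4nJ/N$. Letting $J\to\infty$, we obtain $\nu(V^\pm)\le4n/N\le4/n$.

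The function $|S_n|+|S_n\circ f^n|-|S_{2n}|$ is at most $2R$ outside $V^-\cup V^+$, and at most $2n\log A$ everywhere. Consequently,
\[
\Lambda_n(\nu)-\Lambda_{2n}(\nu)\ \le\ \frac Rn+\frac{8\log A}{n}\ \le\ C\,\frac{\log A+\log^2n}{n}.
\]
Summing over $n,2n,4n,\dots$ gives (\ref{e.main}). Finally, each $\Lambda_n$ is continuous in $(p,b,\nu)$, and the convergence is locally uniform.
\end{proof}

\section{Saddle-node bifurcations: Continuity and non-Diophantine frequencies}\label{s.sn}

Let $X=[\gamma^-,\gamma^+]$ be an interval and $\Gamma=\T^d\times X$. Let $H_{q,\theta}(x)$ be $C^2$ in $(q,\theta,x)$, where $q$ ranges over a compact ball in some Euclidean space. Assume $H'_{q,\theta}>0$ and $H''_{q,\theta}>0$ on $X$. For $\pi=(\alpha,q,b)$ with $b>0$, we consider
\begin{equation}\label{e.sn}
f_\beta(\theta,x)=\big(\theta+\alpha,\ H_{q,\theta}(x)+\beta+b\,g(\theta)\big),\qquad\beta\in[0,1].
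\end{equation}
An \emph{invariant graph} is a measurable function $\varphi:\T^d\to X$ with $f_{\beta,\theta}(\varphi(\theta))=\varphi(\theta+\alpha)$ for all $\theta$. We call $\pi$ \emph{admissible} if $f_{0,\theta}(\gamma^\pm)\ge\gamma^\pm$ for all $\theta$, the map $f_0$ has two disjoint continuous invariant graphs, and $f_1$ has no invariant graph. The next statement collects Theorems 2.1, 2.2 and 6.1 of \cite{AJ}. The convexity argument behind it goes back to Keller \cite{K}.

\begin{theorem}[\cite{AJ}]\label{t.aj}
If $\pi$ is admissible, there is $\beta_c=\beta_c(\pi)\in(0,1)$ such that $f_\beta$ has invariant graphs if and only if $\beta\le\beta_c$. In that case there are a lowest and a highest one, $\varphi^-_\beta\le\varphi^+_\beta$. They are continuous and disjoint for $\beta<\beta_c$.

Let $\beta\le\beta_c$ and let $\mu'$ be an ergodic measure of the translation. Then every ergodic measure on $\Gamma$ that projects to $\mu'$ is carried by $\varphi^-_\beta$ or $\varphi^+_\beta$. Either the two graphs agree $\mu'$-a.e.\ and have exponent zero, or $\varphi_\beta^-$ has a negative and $\varphi_\beta^+$ a positive exponent.
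\end{theorem}

Let $\nu^\pm$ be the lifts of Lebesgue measure to $\varphi^\pm_\beta$, and put $L^\pm(\pi,\beta)=\lambda(\nu^\pm)$. Theorem~\ref{t.aj}, applied to the ergodic components of Lebesgue measure, shows that $L^\pm=\pm\Lambda(\nu^\pm)$. The bifurcation is \emph{non-smooth} if $L^-(\pi,\beta_c)<0<L^+(\pi,\beta_c)$. For rationally independent $\alpha$, this means that $\varphi^-_{\beta_c}$ is an SNA and $\varphi^+_{\beta_c}$ a strange non-chaotic repeller.

\begin{theorem}[Continuity at the bifurcation]\label{t.continuity}
For prevalent $g$, the functions $L^\pm$ are continuous on $\{(\pi,\beta):\pi\text{ admissible},\ 0\le\beta\le\beta_c(\pi)\}$. The critical exponents $L^\pm(\pi,\beta_c(\pi))$ are continuous on the set of admissible $\pi$.
\end{theorem}

\begin{theorem}[Non-Diophantine frequencies]\label{t.liouville}
Fix $\pi=(\alpha,q,b)$ with $\alpha$ not Diophantine. Then for prevalent $g$ the following holds. If $\pi$ is admissible, the bifurcation is non-smooth.
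\end{theorem}

\begin{remarks}
(a) By Theorem~\ref{t.continuity}, non-smoothness is an open condition on $\pi$. Along any path of admissible parameters, the critical exponents leave zero continuously. This includes paths in $\alpha$ through Liouville and rational values.

(b) For Diophantine $\alpha$, KAM theory gives a neutral smooth torus when an autonomous saddle-node is weakly forced (see \cite{BHTB} for flows). So the arithmetic condition in Theorem~\ref{t.liouville} is the natural one. We do not decide whether, for Diophantine $\alpha$ and typical $g$ of any size, vanishing critical exponents imply a smooth torus.
\end{remarks}

\begin{proof}[Proof of Theorem~\ref{t.continuity}]
Take $g$ as in Theorem~\ref{t.main}, for $p=(\alpha,q,\beta)$, using Remarks~\ref{r.main}(b) and (c). Let $(\pi_j,\beta_j)\to(\pi,\beta)$ in the given set, and let $\nu$ be a limit of the measures $\nu_j^-$ on the lower graphs. Then $\nu$ is invariant, lives on $\Gamma$ and projects to Lebesgue measure. Since $\lambda$ and $\Lambda$ are both continuous, the identity $\lambda(\nu_j^-)=-\Lambda(\nu_j^-)$ passes to the limit. Hence $\lambda(\theta,x)\le0$ for $\nu$-a.e.\ point. By Theorem~\ref{t.aj}, almost every ergodic component of $\nu$ is then carried by $\varphi^-_\beta$. Thus $\nu=\nu^-$, and $L^-$ is continuous. The proof for $L^+$ is the same.

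It remains to see that $\beta_c$ is continuous. An invariant graph exists if and only if every fibre contains a point whose full orbit stays in $\Gamma$. This is a closed condition, so $\beta_c$ is upper semi-continuous. If $\beta<\beta'<\beta_c(\pi)$, the continuous graph $\varphi=\varphi^-_{\beta'}$ satisfies $f_{\beta,\theta}(\varphi(\theta))<\varphi(\theta+\alpha)$. This inequality persists for admissible $\pi'$ near $\pi$. The region between $\gamma^-$ and $\varphi$ is then forward invariant, and contains a full orbit over every $\theta$. Hence $\beta_c(\pi')\ge\beta$.
\end{proof}

For Theorem~\ref{t.liouville} we use the following consequence of convexity.

\begin{lemma}\label{l.convex}
Let $f_0,\dots,f_{2n-1}$ be convex on $X$, with $A^{-1}\le f_i'\le A$. Suppose $x_i,y_i\in X$ satisfy $x_{i+1}=f_i(x_i)$ and $y_{i+1}\ge f_i(y_i)+\eps$, where $0<\eps\le1/2$. Put $a_i=f_i'(x_i)$. Then
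\[
\Big|\sum_{i=0}^{n-1}\log a_i\Big|+\Big|\sum_{i=n}^{2n-1}\log a_i\Big|\ \ge\ c\,\eps n-C\log(1/\eps),
\]
where $c,C>0$ depend only on $A$ and $|X|$.
\end{lemma}

\begin{proof}
By convexity, $d_i=y_i-x_i$ satisfies $d_{i+1}\ge a_id_i+\eps$. Also $|d_i|\le|X|$. If $d_n\ge0$, then $d_i\ge\eps$ for $i>n$, and
\[
\log d_{i+1}\ge\log a_i+\log d_i+\log\big(1+\eps/(A|X|)\big).
\]
Summing over $n<i<2n$ gives the claim. If $d_n<0$, then $d_i\le-\eps/A$ for $i<n$, and
\[
\log a_i+\log|d_i|\ge\log|d_{i+1}|+\log(1+\eps/|X|).
\]
Summing over $0\le i<n-1$ gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.liouville}]
By scaling we may take $b=1$, and we drop $q$ from the notation. Choose $k_j\in\Z^d$ with $|k_j|\ge2$ and $\|k_j\cdot\alpha\|\le\delta_j:=|k_j|^{-j}$. Put $n_j=\lceil\delta_j^{-1/2}\rceil$ and $\eps_j=\delta_j^{1/4}$. Define the continuous function
\[
E_j(\theta)=\max_{y_0,\dots,y_{2n_j}\in X}\ \min_{0\le i<2n_j}\big(y_{i+1}-H_{\theta+i\alpha}(y_i)-g(\theta+i\alpha)\big).
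\]
Let $B_j$ be the Borel set of those $g$ for which $G=\{\theta:E_j(\theta)\le\min E_j+\eps_j\}$ has measure greater than $9/10$.

We claim that a prevalent $g$ lies outside $B_j$ for infinitely many $j$. Let
\[
g=g_0+\sum_j\xi_j\cos(2\pi k_j\cdot\theta),
\]
with independent $\xi_j$ uniformly distributed in $[-\delta_j^{1/8},\delta_j^{1/8}]$. The series converges in $C^\infty$. Fix all coefficients except $\xi_j$. Along $2n_j$ steps of an orbit, $\cos(2\pi k_j\cdot\theta)$ varies by $O(\delta_j^{1/2})$. So changing $\xi_j$ from $\xi$ to $\xi'$ changes $E_j(\theta)$ by
\[
-(\xi'-\xi)\cos(2\pi k_j\cdot\theta)+O(\delta_j^{1/2}).
\]
Suppose both values give $g\in B_j$. The two sets $G$ then intersect in measure greater than $4/5$. So they have common points $\theta_0$ and $\theta_1$ where the cosine is $\ge1/2$ and $\le-1/2$, respectively. For both values of $\xi_j$ we have $|E_j(\theta_0)-E_j(\theta_1)|\le\eps_j$. It follows that $|\xi-\xi'|\le2\eps_j+O(\delta_j^{1/2})$. Thus $\Prob(g\in B_j)=O(\delta_j^{1/8})$, which tends to zero and proves the claim.

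Now let $g$ satisfy both the claim and Theorem~\ref{t.main}, and suppose $\pi$ is admissible. Taking $y_i=\varphi^-_{\beta_c}(\theta+i\alpha)$ shows that $E_j\ge\beta_c$ everywhere. If $g\notin B_j$, then $E_j\ge\beta_c+\eps_j$ on a set of measure at least $1/10$. For $\theta$ in this set, Lemma~\ref{l.convex} applies to every orbit of $f_{\beta_c}$ in $\Gamma$ over $\theta$. For large such $j$ we obtain $\Lambda_{n_j}(\nu^\pm)\ge c'\delta_j^{1/4}$, with $c'>0$ independent of $j$. By (\ref{e.main}),
\[
\Lambda(\nu^\pm)\ \ge\ c'\delta_j^{1/4}-C\delta_j^{1/2}\log^2\delta_j\ >\ 0 .\qedhere
\]
\end{proof}

\section{Non-zero exponents at every parameter}\label{s.nonzero}

We first consider steep fibre maps. Let $(\omega_\alpha)$ be a family of base maps satisfying (a1) and (a2), with $\alpha$ in a bounded set. The main case is the family of all translations. Let $(h_a)_{a\ge e}$ be circle diffeomorphisms such that
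\[
f_{\alpha,\tau,a}(\theta,x)=\big(\omega_\alpha(\theta),\ h_a(x)+\tau+g(\theta)\big)
\]
satisfies (a3) and (a4) with $A=a^{\mathrm{const}}$, for $\tau$ in a bounded interval. Fix a compact set $X\subseteq\T$ and an integer $K$. We assume that for every $\eps>0$ and all large $a$ there are sets $I,J\subset\T$, each a union of at most $K$ arcs of length $\eps$, such that the following hold for $x\in X$.
\begin{itemize}
\item[(s1)] If $x\notin I$, then $h_a(x)\in J$ and $h_a'(x)\le a^{-1+\eps}$.
\item[(s2)] If $h_a(x)\notin J$, then $h_a'(x)\ge a^{1-\eps}$.
\end{itemize}

\begin{theorem}[Steep fibre maps]\label{t.steep}
For prevalent $g$ and every $\eta>0$ there is $a_0$ such that
\[
\Lambda(\nu)\ge(1-\eta)\log a
\]
for all $a\ge a_0$, all $\alpha$, all $\tau$ and all $f_{\alpha,\tau,a}$-invariant measures $\nu$ on $\T^d\times X$ that project to $\mu$.
\end{theorem}

\begin{proof}
For $\theta\ne\theta'$, the variable $\gamma(\theta)-\gamma(\theta')$ has a density. Since $\mu$ has no atoms, Fubini's theorem shows that for prevalent $g$ the image of $\mu$ under $g \bmod 1$ has no atoms. Take such a $g$ which also satisfies Theorem~\ref{t.main}.

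Call $\theta$ \emph{critical} if $J+\tau+g(\theta)$ meets $I$. Then $\tau+g(\theta)$ lies in one of $K^2$ arcs of length $2\eps$. So the critical points have measure at most $\kappa=\kappa(\eps)$, where $\kappa\to0$ as $\eps\to0$, uniformly in $a$ and $\tau$.

Split $\T^d\times X$ into the sets $U^-=\{x\notin I\}$ and $U^+=\{h_a(x)\notin J\}$, which are disjoint by (s1), and the remainder $U^0$. Up to a $\nu$-null set, a point of $U^-\cup U^0$ over a non-critical $\theta$ is mapped into $U^-$. By invariance of $\nu$, this gives
\[
\nu(U^0)\le\kappa\qquad\text{and}\qquad\nu(f^{-1}U^-\setminus U^-)=\nu(U^-\setminus f^{-1}U^-)\le\kappa .
\]
Outside a set of measure $3n\kappa$, the first $n$ points of an orbit therefore all lie in $U^-$ or all lie in $U^+$. With (\ref{e.main}) we obtain
\[
\Lambda(\nu)\ \ge\ (1-3n\kappa)(1-\eps)\log a-C\,\frac{\log a+\log^2n}{n}.
\]
Now choose $n$ large, then $\eps$ small, and then $a$ large.
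\end{proof}

Next, we fix the fibre map and let the amplitude grow. Let $h$ be an orientation-preserving $C^2$ circle diffeomorphism which is not a rotation, and consider
\begin{equation}\label{e.large}
f_{\alpha,\tau,b}(\theta,x)=\big(\theta+\alpha,\ h(x)+\tau+b\,g(\theta)\big).
\end{equation}
By Jensen's inequality,
\[
\lambda^-:=\int_\T\log h'\,dx\ <\ 0\ <\ \int_\T h'\log h'\,dx=:\lambda^+ .
\]
Let $O_n=\{\alpha\in\T^d:j\alpha\ne0\text{ for }j=1,\dots,n\}$. Its complement is finite.

\begin{theorem}[Large amplitude]\label{t.large}
For prevalent $g$ and every $\eps>0$ there is $n$ with the following property. For each compact $O\subset O_n$ there is $b_0$ such that, for all $b\ge b_0$, all $\tau$ and all rationally independent $\alpha\in O$, every ergodic measure $\nu$ of $f_{\alpha,\tau,b}$ satisfies
\[
|\lambda(\nu)-\lambda^-|<\eps\qquad\text{or}\qquad|\lambda(\nu)-\lambda^+|<\eps .
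\]
\end{theorem}

We compare (\ref{e.large}) with the randomly forced map
\[
F(w,x)=(\sigma w,\ h(x)+w_0)\qquad\text{on }\T^\Z\times\T ,
\]
where $\sigma$ is the shift. Let $\hat\nu$ be an ergodic measure of $F$ which projects to the product measure $\Leb^\Z$. We use the invariance principle of Ledrappier \cite{L}, in the nonlinear form of Avila and Viana \cite[Theorem~B]{AV}, applied to $F$ and $F^{-1}$. It says that the conditional measures $\hat\nu_w$ depend only on $(w_j)_{j\ge0}$ if $\lambda(\hat\nu)\ge0$, and only on $(w_j)_{j<0}$ if $\lambda(\hat\nu)\le0$.

\begin{lemma}\label{l.random}
Every such $\hat\nu$ has exponent $\lambda^-$ or $\lambda^+$.
\end{lemma}

\begin{proof}
Regard the orbit $(x_j)$ as a stationary process. If $\lambda(\hat\nu)\le0$, then $x_0$ is independent of $w_0$. So $x_1=h(x_0)+w_0$ is uniformly distributed, and $\lambda(\hat\nu)=\lambda^-$. If $\lambda(\hat\nu)\ge0$, then $x_0$ is independent of $w_{-1}$. So $h(x_{-1})=x_0-w_{-1}$ is uniformly distributed. Hence $x_{-1}$ has density $h'$, and $\lambda(\hat\nu)=\lambda^+$.
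\end{proof}

\begin{lemma}\label{l.equi}
For prevalent $g$, all $n$ and all $k\in\Z^{n+1}\setminus\{0\}$, the functions $\Phi_\alpha(\theta)=\sum_{j=0}^nk_jg(\theta+j\alpha)$ satisfy
\[
\int_{\T^d}e^{2\pi ib\Phi_\alpha(\theta)}\,d\theta\ \to\ 0\qquad(b\to\infty),
\]
uniformly for $\alpha$ in compact subsets of $O_n$.
\end{lemma}

\begin{proof}
Let $g=g_0+\gamma$. Let $Z(\alpha,\theta)\in\R^{2d+1}$ consist of the derivatives $\partial_1^l\Phi_\alpha(\theta)$, $l=1,\dots,2d+1$, in the first coordinate. For $\alpha\in O_n$ the points $\theta+j\alpha$ are distinct, and trigonometric polynomials realise all finite jets at distinct points. So $Z(\alpha,\theta)$ is a non-degenerate Gaussian vector, whose density is locally uniformly bounded.

Cover a compact subset of $O_n\times\T^d$ by $O(r^{-2d})$ small balls of radius $r$. If $Z$ is $M$-Lipschitz on these balls and has a zero in one of them, then $|Z|\le Mr$ at its centre. For fixed $M$ this has probability $O(r^{-2d}r^{2d+1})$. Letting $r\to0$, we see that almost surely $Z$ has no zero on $O_n\times\T^d$.

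For such $g$ and $\alpha\in O_n$, the zeros of $\partial_1\Phi_\alpha$ are isolated on every circle in the first coordinate direction. They thus form a closed null set. Remove a neighbourhood of small measure by a smooth cutoff, and integrate by parts on the rest. The resulting bound is uniform for $\alpha'$ near $\alpha$, and compactness finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.large}]
Take $g$ as in Lemma~\ref{l.equi} and in Theorem~\ref{t.main}, with $p=(\alpha,\tau)\in[0,1]^{d+1}$ and $A$ constant. Suppose the statement fails for some $\eps$. Then for each $n$ there are counterexamples with $\alpha$ in a fixed compact subset of $O_n$ and $b$ arbitrarily large. By Lemma~\ref{l.equi} we can choose one of them, $(\alpha_n,\tau_n,b_n,\nu_n)$, with the following property. For the distribution of $(\tau_n+b_ng(\theta+j\alpha_n))_{j=0}^n$ on $\T^{n+1}$, all Fourier coefficients with $0<|k|\le n$ have modulus at most $1/n$.

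The measure $\nu_n$ projects to Lebesgue measure, since $\alpha_n$ is rationally independent. Push it forward under
\[
(\theta,x)\mapsto\big((\tau_n+b_ng(\theta+j\alpha_n))_{j\in\Z},\ x\big).
\]
This gives an $F$-invariant measure with the same values of $\lambda$, $\Lambda$ and all $\Lambda_l$. A subsequence converges to an $F$-invariant measure $\hat\nu$ which projects to $\Leb^\Z$. Along it, $\lambda(\nu_n)\to\lambda(\hat\nu)$ and $\Lambda_l(\nu_n)\to\Lambda_l(\hat\nu)$ for each $l$. Because (\ref{e.main}) is uniform in $b$, also $\Lambda(\nu_n)\to\Lambda(\hat\nu)$.

The $\nu_n$ are ergodic, so $\Lambda(\hat\nu)=|\lambda(\hat\nu)|$. By Lemma~\ref{l.random}, almost every ergodic component of $\hat\nu$ has exponent $\lambda^-$ or $\lambda^+$. The last identity shows that only one of these values occurs. So $\lambda(\nu_n)$ tends to $\lambda^-$ or $\lambda^+$ along the subsequence, a contradiction.
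\end{proof}

Finally, let $\alpha$ be rationally independent. The fibred rotation number $\mathrm{rot}(\tau)$ is continuous and non-decreasing, and $\mathrm{rot}(\tau+1)=\mathrm{rot}(\tau)+1$ \cite{H}. We call $\tau$ \emph{mode-locked} if $\mathrm{rot}$ is constant near $\tau$. Every rotation number is attained at a parameter that is not mode-locked.

\begin{corollary}\label{c.sna}
Let the base be a rationally independent translation. Assume the situation of Theorem~\ref{t.steep} with $X=\T$ and $\eta<1$, or that of Theorem~\ref{t.large} with $\eps<\min|\lambda^\pm|$. If $\tau$ is not mode-locked, then every minimal set carries an ergodic measure with negative exponent and one with positive exponent.
\end{corollary}

Such a minimal set is not a finite union of continuous invariant tori, since it would then be uniquely ergodic. The two measures are a strange non-chaotic attractor and repeller.

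\begin{proof}
No ergodic measure has exponent zero. Suppose all those on a minimal set $M$ have negative exponent. By the semi-uniform ergodic theorem \cite{StS}, $(f^n_\theta)'\le1/2$ on $M$ for some $n$. So this derivative is at most $3/4$ on a neighbourhood of $M$. For $\tau'$ near $\tau$, the lifted orbits of a point of $M$ under the two maps then stay close for all positive times. Hence $\mathrm{rot}(\tau')=\mathrm{rot}(\tau)$, and $\tau$ is mode-locked. If all exponents on $M$ are positive, the same argument applies to the inverse.
\end{proof}

\section{Some examples}\label{s.examples}

We begin with the family used in \cite[Section~8]{AJ} to illustrate non-smooth bifurcations, now with a general forcing function. After the change of variables $x\mapsto-x$ it reads
\begin{equation}\label{e.arctan}
f_\beta(\theta,x)=\big(\theta+\alpha,\ \arctan(ax)+2\beta+g(\theta)\big),\qquad x\in[-2,-a^{-2}].
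\end{equation}

\begin{corollary}
For prevalent $g$ with $0<g<\pi/2$ there is $a_0$ such that (\ref{e.arctan}) undergoes a non-smooth saddle-node bifurcation for all $a\ge a_0$ and all $\alpha\in\T^d$. The critical exponents are $\pm(1+o(1))\log a$ as $a\to\infty$, uniformly in $\alpha$.
\end{corollary}

\begin{proof}
The fibre maps are increasing and strictly convex on the given interval. For large $a$ they move both endpoints upwards, and $f_1$ maps every point above $0$. Let $c=(\max g-\pi/2)/2<0$. For large $a$, the fibre maps of $f_0$ contract $[-2,c]$ into $[-2,c)$, and their inverses contract $[c,-a^{-2}]$ into $(c,-a^{-2}]$. This gives two disjoint continuous invariant graphs. So Theorem~\ref{t.aj} applies; the factor $2$ in front of $\beta$ plays no role.

On $X=[-2,0]$, take $I=[-\eps,0]$ and $J=[-\pi/2,-\pi/2+\eps]$. If $x<-\eps$ and $a\ge\eps^{-2}$, then $\arctan(ax)\in J$ and the derivative is at most $1/(a\eps^2)$. If $\arctan(ax)\notin J$, then $|ax|\le1/\eps$ and the derivative is at least $a/(1+\eps^{-2})$. Thus (s1) and (s2) hold for large $a$. Theorem~\ref{t.steep} and Remark~\ref{r.main}(c) give the lower bound on the exponents. The upper bound holds because the derivative lies between $1/(5a)$ and $a$.
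\end{proof}

Our second example is the forced Arnold circle map
\[
(\theta,x)\mapsto\Big(\theta+\alpha,\ x+\tau+\frac a{2\pi}\sin(2\pi x)+b\,g(\theta)\Big),\qquad0<a<1 .
\]
Its fibre maps are never steep. The rigorous SNAs of \cite{J2} require forcing with a narrow peak, and are obtained on a set of parameters of positive measure. Here Theorem~\ref{t.large} applies for every fixed $a\in(0,1)$, with
\[
\lambda^-=\log\frac{1+\sqrt{1-a^2}}2,\qquad\lambda^+=\lambda^-+1-\sqrt{1-a^2}.
\]
Let $g$ be taken from the prevalent set, let $\alpha$ be any rationally independent vector, and let $b$ be large. By Corollary~\ref{c.sna}, every $\tau$ is then either mode-locked or has an SNA with exponent close to $\lambda^-$. In particular, there is an SNA at both ends of every mode-locking plateau, and there are SNAs with every prescribed rotation number.

\end{document}
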